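\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{hyp}[theor]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Bc}{\mathcal B}
\newcommand{\As}{\mathsf A}
\newcommand{\ub}{\mathbf u}
\newcommand{\vb}{\mathbf v}
\newcommand{\wb}{\mathbf w}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\cfr}{\mathfrak c}
\newcommand{\nfr}{\mathfrak n}
\newcommand{\hfr}{\mathfrak h}
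\newcommand{\one}{\mathds 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
\newcommand{\substep}[1]{\medskip\noindent\textit{Substep} #1.}

\title[Derivation of the Doi model]{Homogenization of Brownian rod suspensions\\and derivation of the Doi model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider many slender rigid Brownian rods that translate and rotate in a three-dimensional steady Stokes fluid and interact through the flow that they create. The rods satisfy no-slip conditions, except at near contact, where they are made permeable and may cross. In the scaling where their effect on the fluid is of order one, we prove propagation of chaos towards the Doi model, with both its elastic and its viscous stress. The result is quantitative, needs no smallness assumption, and holds as long as the limiting solution is smooth. The proof treats Brownian torques as the swimming forces of an active suspension. It combines slender-body correctors with a relative entropy whose reference state is evaluated on a mollification of the microscopic configuration.
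\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
Solutions of rod-like molecules are viscoelastic. The flow aligns the rods, Brownian motion disorders them, and the rods act back on the fluid in two ways: their resistance to stretching creates a \emph{viscous} stress, and their thermal rotation creates an \emph{elastic} stress. The standard description of this coupling is the Doi model, which goes back to~\cite{KA,HL,DE}. It consists of a Fokker--Planck equation for positions and orientations, coupled to a fluid equation that contains the two stresses. Its derivation from the motion of individual Brownian particles in a fluid is stated as an open problem in~\cite[Section~1.3]{HLM} and~\cite[Remark~1.1]{D23}, and it is the object of this work.

Earlier results cover separate parts of the picture. For a frozen configuration of particles, viscous stresses are obtained by homogenization, see~\cite{HW,DG}. For moving non-Brownian particles, H\"ofer and Schubert~\cite{HS} captured Einstein's correction for spheres, and Duerinckx~\cite{D23} derived a Doi-type model for elongated particles. In these dynamical results the particles are well separated and their stress is a small perturbation; in~\cite{D23} the volume fraction is $\ll1/\log N$, where $N$ is the number of particles. For Brownian particles, H\"ofer, Leocata and Mecherbet~\cite{HLM} derived the elastic stress from a system in which the centers are fixed and the orientations evolve independently of the fluid. Finally, H\"ofer, Mecherbet and Schubert~\cite{HMS} exhibited a real obstruction. Orientations interact through a kernel of size $|x|^{-3}$, so that two lattices with the same macroscopic density can rotate differently, and no mean-field model holds for all configurations.

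We derive the fully coupled model, with both stresses of order one. For particles of bounded aspect ratio this would require a positive volume fraction. We take instead the rods to be slender, with half-length $\ell$ and radius $a\ll\ell$. The relevant regime is then $N\ell^3\simeq\log(\ell/a)$. The volume fraction tends to zero, but the ball circumscribed to a rod meets a diverging number of other rods, so methods for well-separated particles do not apply. The obstruction of~\cite{HMS} is avoided because we start from chaotic data and show that the Brownian dynamics keeps them chaotic.

Our approach shares some features with the homogenization of active suspensions by Bernou, Duerinckx and Gloria~\cite{BDG}. They absorb the large, locally neutral forces of swimmers into an active corrector, which complements the passive corrector due to rigidity. They identify the active stress by reciprocity, and compare the flow with the resulting ansatz by an energy estimate. Most importantly, they do not evaluate the active forces on the limit. They evaluate them on a mollification of the \emph{microscopic} solution, and close this loop only at the end of the proof.

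A Brownian rod can be viewed as an active particle whose swimming force is the thermodynamic torque, and, as in~\cite{BDG}, we use an ansatz that is rigid on the particles. Our main tool is a relative entropy estimate, in the spirit of Yau~\cite{Yau}, Jabin and Wang~\cite{JW}, and Bresch, Jabin and Wang~\cite{BJW}. The comparison with the limiting torques alone does not close: a region of high density $\rho$ contributes $\rho^2$ to the error but only $\rho\log\rho$ to the entropy. We therefore let the reference torques depend on the mollified microscopic density and switch them off where it is large. The cost of this modification is estimated in the last step.

\subsection{Reminder on the Doi model}
Let $\T:=\R^3/\mathbb Z^3$ and $Z:=\T\times\Sp^2$. We write $z=(x,\xi)\in Z$ for the center and direction of a rod, and $\Pi_\xi:=\Id-\xi\otimes\xi$. Given $\beta>0$ and a smooth force $h(t,x)$ with zero spatial mean, the Doi model for the density $f(t,z)$ and the velocity $\bar u(t,x)$ reads
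\begin{equation}\label{eq:Doi}
\left\{\begin{array}{l}
\partial_tf+\bar u\cdot\nabla_xf+\Div_\xi\big(f\,\Pi_\xi(\nabla\bar u)\xi\big)=\tfrac1\beta\triangle_\xi f,\\[1mm]
-\triangle\bar u+\nabla\bar p=h+\Div(\tau),\qquad\Div(\bar u)=0,\qquad\int_\T\bar u=0,\\[1mm]
\displaystyle\tau=\int_{\Sp^2}(3\xi\otimes\xi-\Id)f\,d\xi+\tfrac\beta2\int_{\Sp^2}\big(\xi\cdot(\nabla\bar u)\xi\big)\,\xi\otimes\xi\,f\,d\xi.
\end{array}\right.
\end{equation}
The two terms in $\tau$ are the elastic and the viscous stress. A translational diffusion is sometimes added; it is of order $\ell^2$ and disappears in our limit. We refer to~\cite{OT,LM,La} for the analysis of such systems.

\begin{hyp}[Macroscopic solution]\label{hyp:macro}
The pair $(f,\bar u)$ is a smooth solution of~\eqref{eq:Doi} on $[0,T]$, with $f>0$ and $\int_Zf=1$.
\end{hyp}

Every smooth positive probability density generates such a solution for a short time, by the usual iteration in Sobolev spaces. Indeed, for $f\ge0$ the viscous stress is dissipative, so the fluid equation is coercive and $\bar u$ gains one derivative over $f$, while the first equation propagates regularity and positivity.

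\subsection{Hydrodynamic model for Brownian rods}\label{sec:model}

\subsubsection{Rods in a given configuration}
For $z=(x,\xi)$, let $\Sigma(z):=\{x+s\xi:|s|\le\ell\}$ be the axis and let $I^r(z)$ be its open $r$-neighborhood. The rod is the set $I(z):=I^a(z)$. For a configuration $X=(z_1,\dots,z_N)\in Z^N$ we write $\Sigma_i,I_i^r,I_i$ accordingly. Fix $\vartheta\in(0,1]$ and define the set of rods that are not in near contact,
\[J_0(X):=\big\{i:\dist(I_i,I_n)\ge\vartheta a\ \text{for all }n\ne i\big\}.\]
We impose the no-slip condition on a subset $J(X)\subset J_0(X)$ with Borel dependence on $X$, and the other rods are permeable. The main case is $J=J_0$. The proof also covers, for instance, $J=\varnothing$.

Let $\Vc$ be the space of divergence-free fields in $H^1(\T)^3$ with zero mean. An \emph{admissible motion} is a family $\vb=(v,V_1,\dots,V_N)$, where $v\in\Vc$, where $V_i(y)=U_i+\Omega_i\times(y-x_i)$ is a rigid motion of $I_i$, and where $v=V_i$ in $I_i$ for all $i\in J$. It moves the configuration with velocity
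\[\dot X[\vb]:=\big(U_i,\Omega_i\times\xi_i\big)_{1\le i\le N}.\]
The dissipation is the scalar product
\[\Qc(\vb,\vb'):=\int_\T\nabla v:\nabla v'+a^{-2}\sum_{i\notin J}\int_{I_i}(v-V_i)\cdot(v'-V_i'),\qquad\Qc(\vb):=\Qc(\vb,\vb).\]
Given forces and torques on the rods, in the form of a tangent vector $\mathsf F$ to $Z^N$ at $X$, the motion $\ub=(u,\ldots)$ of the suspension is the unique admissible motion such that
\begin{equation}\label{eq:Stokes}
\Qc(\ub,\vb)=\int_\T h\cdot v+\mathsf F\cdot\dot X[\vb]\qquad\text{for all admissible }\vb.
\end{equation}
This is the weak form of the Stokes equations, with balance of forces and torques on each rod and with a uniform backflow compensating the total force. If $J=\{1,\ldots,N\}$, it is the exact many-body problem for rigid particles. Rods outside $J$ are rigid porous bodies with Brinkman length $a$.

\subsubsection{Resulting stochastic dynamics}
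By linearity, $\dot X[\ub]=\mathsf b(t,X)+\mathsf M(X)\mathsf F$, where $\mathsf M$ is the symmetric mobility matrix. As in~\cite{DE,B77}, Brownian motion is described by the thermodynamic forces
\begin{equation}\label{eq:force}
\mathsf F=-\tfrac1N\nabla_X\log P,
\end{equation}
where $P(t,X)$ is the density of the law of the configuration. The value $\frac1N$ of the temperature is a choice of time unit. The continuity equation $\partial_tP+\Div_X(P\dot X[\ub])=0$ is then the Smoluchowski equation
\begin{equation}\label{eq:Smol}
\partial_tP+\Div_X(P\mathsf b)=\tfrac1N\Div_X(\mathsf M\nabla_XP),\qquad P|_{t=0}=P^\circ.
\end{equation}
For fixed $N,\ell,a$, the coefficients are bounded. They are Borel, since for fixed $J$ the minimal energy associated with~\eqref{eq:Stokes} is semicontinuous in $X$. Moreover $\mathsf M$ is uniformly positive definite, since by Lemma~\ref{lem:trunc} below any value of $\dot X$ is realized by an admissible motion with $\Qc(\vb)\le C_{N,\ell,a}|\dot X|^2$. Hence, for any probability density $P^\circ\in\Ld^2(Z^N)$, equation~\eqref{eq:Smol} has a unique weak solution in $C([0,T];\Ld^2)\cap\Ld^2([0,T];H^1)$, and it is a probability density. We denote by $\E$ the expectation under $P(t,\cdot)$, and by $\ub=\ub(t,X)$ the motion defined by~\eqref{eq:Stokes} and~\eqref{eq:force}.

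\begin{hyp}[Scaling]\label{hyp:scal}
In terms of $L:=\log(\ell/a)$, we have $\beta=\dfrac{8\pi N\ell^3}{3L}$.
\end{hyp}

\subsection{Heuristics and relation to the physics literature}\label{sec:heur}
Set $\phi:=\log f$. The first equation in~\eqref{eq:Doi} reads $\partial_tf+\Div_z(f\bar c)=0$, where
\[\bar c(z):=(\bar u(x),\bar\eta(z)),\qquad\bar\eta(z):=\Pi_\xi(\nabla\bar u(x))\xi-\tfrac1\beta\nabla_\xi\phi(z).\]
We associate with $\bar c(z)$ the rigid motion $\bar V_z(y):=\bar u(x)+(\xi\times\bar\eta(z))\times(y-x)$ and the relative velocity $b_z:=\bar V_z-\bar u$. On the axis, Taylor's formula gives
\begin{equation}\label{eq:b-axis}
b_z(x+s\xi)=-s\Big(\big(\xi\cdot(\nabla\bar u(x))\xi\big)\xi+\tfrac1\beta\nabla_\xi\phi(z)\Big)+O(\ell^2).
\end{equation}
Slender-body theory~\cite{B70,B71} predicts that the rod exerts the force $\frac{4\pi}L(\Id-\frac12\xi\otimes\xi)b_z$ per unit length. By Hypothesis~\ref{hyp:scal}, this is to leading order $-\frac{3s}{2N\ell^3}m(z)$, where
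\[m(z):=\tfrac\beta2\big(\xi\cdot(\nabla\bar u(x))\xi\big)\xi+\nabla_\xi\phi(z).\]
The first term is a passive tension, which does no work in a rigid motion. The second one balances the Brownian torque and plays the role of an active force. Summing these force dipoles gives the stress in~\eqref{eq:Doi}: an integration by parts on the sphere indeed shows that
\begin{equation}\label{eq:tau}
\tau=\int_{\Sp^2}m\otimes\xi\,f\,d\xi.
\end{equation}
Rigorous slender-body theory for one or finitely many filaments can be found in~\cite{MOS,HPS}. We only need its leading order, which we prove in Section~\ref{sec:cor} in the required form.

\subsection{Main result: propagation of chaos}
The distance from chaos is measured by the relative entropy per particle,
\[\Hc(t):=\frac1N\int_{Z^N}P(t)\log\frac{P(t)}{f(t)^{\otimes N}}.\]

\begin{theor}[Derivation of the Doi model]\label{th:main}
Let Hypotheses~\ref{hyp:macro} and~\ref{hyp:scal} hold. There is a constant $C$, depending only on $\beta,\vartheta,T,f,\bar u$, such that the following holds whenever $\ell\le\frac1C$ and $L\ge C$. For any probability density $P^\circ\in\Ld^2(Z^N)$, the solution of~\eqref{eq:Stokes}--\eqref{eq:Smol} satisfies
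\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\Hc(t)+\int_0^T\E\Big[\|u-\bar u\|_{\Ld^2(\T)}^2\Big]dt\,\le\,C\Big(\Hc(0)+\frac{\log L}L+\ell^2\Big).
\end{equation}
\end{theor}

No relation between $\ell$ and $L$ is needed. If $P^\circ=f(0)^{\otimes N}$ and $J=J_0$, then $P$ is symmetric, and subadditivity of the entropy and Pinsker's inequality give for its $k$-rod marginal
\[\sup_{0\le t\le T}\|P_k(t)-f(t)^{\otimes k}\|_{\Ld^1}^2\le Ck\Big(\frac{\log L}L+\ell^2\Big).\]
The same holds if $f(0)^{\otimes N}$ is conditioned on the absence of near contacts: inserting the rods one at a time shows that $\Hc(0)\le CN\ell^2a\le C^2Le^{-L}$ in that case. The proof also yields a corrector result in $H^1$, see~\eqref{eq:final}.

We stress the scope of the theorem. Inertia and walls are not considered, and there is no excluded volume. For $J=J_0$, permeability concerns an expected fraction $O(\frac1L(\Hc+\frac1L))$ of the rods, see Proposition~\ref{prop:stat}(ii), but it allows them to cross. Some assumption of this kind is expected to be necessary for~\eqref{eq:Doi}. As $N\ell^3\to\infty$, the tube picture of~\cite{DE} predicts that rods that cannot cross have a much smaller rotational diffusivity than the value $\frac1\beta$ of an isolated rod. We prove nothing about that entangled problem.

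\bigskip\noindent
{\bf Outline of the article.}
Section~\ref{sec:cor} constructs the correctors. Section~\ref{sec:stat} controls the statistics of the configuration by the entropy. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}.

\bigskip\noindent
{\bf Notation.}
\begin{enumerate}[---]
\item We set $(\nabla v)_{ij}=\partial_jv_i$, $\langle v,v'\rangle:=\int_\T\nabla v:\nabla v'$, and $\|\cdot\|:=\|\cdot\|_{\Ld^2(\T)}$. On $\T$, $|x-y|$ is the geodesic distance. Time is omitted from the notation.
\item The symbols $\lesssim$, $\simeq$, $O(\cdot)$ hide constants that depend only on $\beta,\vartheta,T,f,\bar u$. We always assume that $\ell$ is small and $L$ is large. Note that $N\ell^3\simeq L$.
\item We use the scales $a\ll r_0\ll R\ll\ell$ and the error $\delta$ given by
\[r_0:=\sqrt{a\ell},\qquad R:=\ell L^{-2},\qquad\delta^2:=\tfrac{\log L}L+\ell^2.\]
\item The first two moments of a vector field along an axis are $\As v:=(\As_0v,\As_1v)$,
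\[\As_0v(z):=\frac1{2\ell}\int_{-\ell}^\ell v(x+s\xi)\,ds,\qquad\As_1v(z):=\frac3{2\ell^3}\int_{-\ell}^\ell s\,v(x+s\xi)\,ds.\]
In particular, $\dot X[\vb]=(\As V_i(z_i))_i$. For $G=(G^0,G^1)\in\R^3\times\R^3$ we set $|G|_\ell:=\ell|G^0|+|G^1|$.
\end{enumerate}

\section{Corrector problems}\label{sec:cor}

We build oscillating test functions in the tradition of~\cite{CM,All}, by superposing truncated Stokeslets along the axis of a rod.

\subsection{Line forces}
For $a\le r\le\ell$, define the kernel
\[k_r(y,z):=\frac{\one_{|y-x|\le2\ell}}{\ell^2\,(r+\dist(y,\Sigma(z)))}.\]

\begin{lem}\label{lem:kernel}
For all $y\in\T$ and $z,z'\in Z$,
\begin{gather}
\int_\T k_r(\cdot,z)+\int_Zk_r(y,\cdot)\lesssim1,\qquad\|k_r(\cdot,z)\|^2\lesssim\ell^{-3}\log\tfrac{2\ell}r,\label{eq:k1}\\
\int_\T k_r(\cdot,z)\,k_r(\cdot,z')\lesssim\ell^{-3}\,\one_{|x-x'|\le4\ell}\,\log\frac2{|\xi\times\xi'|}.\label{eq:k2}
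\end{gather}
\end{lem}

\begin{proof}
The bounds~\eqref{eq:k1} follow in cylindrical coordinates. For~\eqref{eq:k2}, rescale to $\ell=1$, replace the segments by the full lines, and assume $\xi\cdot\xi'\ge0$. Let $e$ be the unit vector along $\xi+\xi'$, so that $e\cdot\xi=e\cdot\xi'\ge2^{-1/2}$. The lines meet the plane $\{y\cdot e=t\}$ at points $c(t),c'(t)$, and in this plane the distances to the lines are comparable to $|y-c(t)|$ and $|y-c'(t)|$. The integral over the plane is thus $\lesssim\log(2+|c(t)-c'(t)|^{-1})$. The map $c-c'$ is affine with speed at least $|\xi-\xi'|\ge|\xi\times\xi'|$. Integrating over $t$ in an interval of length $4$ gives~\eqref{eq:k2}.
\end{proof}

Fix a smooth radial function $\sigma$, compactly supported in the unit ball, with $\int\sigma=1$ and $\int|y|^2\sigma=0$. Set $\sigma_r:=r^{-3}\sigma(\frac\cdot r)$ and $v_r:=\sigma_r\ast v$. The Stokeslet $\G(y)=\frac1{8\pi|y|}(\Id+\frac{y\otimes y}{|y|^2})$ is biharmonic away from the origin, and the associated pressure is harmonic. The mean of a biharmonic function $g$ over $\partial B_t(y)$ is $g(y)+\frac{t^2}6\triangle g(y)$, so convolution with $\sigma_r$ changes neither of them outside $B_r$. For $a\le r<r'\le\ell$, the matrix field $W_{r,r'}:=(\sigma_r-\sigma_{r'})\ast\G$ is therefore smooth and divergence-free, and
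\[|\nabla^jW_{r,r'}(y)|\lesssim(r+|y|)^{-1-j}\one_{|y|<r'},\qquad j=0,1.\]
Given $z\in Z$ and a bounded line force $F:[-\ell,\ell]\to\R^3$, set
\[w_F^{r,r'}(y):=\int_{-\ell}^\ell W_{r,r'}(y-x-s\xi)F(s)\,ds.\]
This field is divergence-free and vanishes outside $I^{r'}(z)$. For all $v\in\Vc$,
\begin{equation}\label{eq:line}
\langle w_F^{r,r'},v\rangle=\int_{-\ell}^\ell F(s)\cdot(v_r-v_{r'})(x+s\xi)\,ds,\qquad|\nabla w_F^{r,r'}|\lesssim\ell^2\|F\|_\infty\,k_r(\cdot,z).
\end{equation}

\begin{lem}\label{lem:repr}
For all $v\in\Vc$, $z\in Z$, and $G\in\R^3\times\R^3$,
\begin{equation}\label{eq:near}
|G\cdot\As(v_a-v_R)(z)|\lesssim|G|_\ell\int_{I^R(z)}k_a(\cdot,z)\,|\nabla v|.
\end{equation}
Moreover, there are tensor-valued kernels $\kappa_0,\kappa_1$, independent of $v$, with $|\kappa_0|+|\kappa_1|\lesssim k_R$ and
\begin{equation}\label{eq:far}
\As_0v_R(z)=v_\ell(x)+\ell\int_\T\kappa_0(\cdot,z)\nabla v,\qquad\As_1v_R(z)=\int_\T\kappa_1(\cdot,z)\nabla v.
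\end{equation}
\end{lem}

\begin{proof}
We have $G\cdot\As v(z)=\int F(s)\cdot v(x+s\xi)\,ds$ with $\|F\|_\infty\lesssim\ell^{-2}|G|_\ell$. Hence~\eqref{eq:near} follows from~\eqref{eq:line}. For~\eqref{eq:far}, apply~\eqref{eq:line} to $v_R-v_\ell$, write
\[v_\ell(x+s\xi)-v_\ell(x)=s\int_0^1(\sigma_\ell\ast\nabla v)(x+ts\xi)\,\xi\,dt,\]
and note that $k_R(\cdot,z)\gtrsim\ell^{-3}$ in $B_{2\ell}(x)$.
\end{proof}

\subsection{Single-rod correctors}
We first need a divergence-free truncation that is uniform in the aspect ratio. Write $y=x+s\xi+y^\perp$ with $y^\perp\perp\xi$, and set $H_t(y):=x+s\xi+ty^\perp$. For $0\le t\le1$, the map $H_t$ sends $I^{2a}(z)$ into itself.

\begin{lem}\label{lem:trunc}
For any smooth divergence-free field $e$ on $I^{2a}(z)$, there is a smooth divergence-free field $\Tc e$, compactly supported in $I^{(1+\vartheta/2)a}(z)$, such that $\Tc e=e$ in $I(z)$ and
\[|\nabla\Tc e(y)|\lesssim\sup_{0\le t\le1}\big(|\nabla e|+\tfrac1a|e|\big)(H_t(y)).\]
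\end{lem}

\begin{proof}
Set $A(y):=\int_0^1(\xi\otimes\xi+t\Pi_\xi)\big(e(H_t(y))\times y^\perp\big)\,dt$. This is the homotopy formula for the closed $2$-form associated with $e$. As $H_1=\Id$ and $H_0$ has rank one, it gives $\curl A=e$. Take a cut-off $\eta$ that equals $1$ in $I(z)$, is compactly supported in $I^{(1+\vartheta/2)a}(z)$, and satisfies $|\nabla^j\eta|\lesssim a^{-j}$. Then $\Tc e:=\curl(\eta A)=\eta e+\nabla\eta\times A$ has the stated properties.
\end{proof}

The next lemma provides three extensions of the relative velocity $b_z$ of Section~\ref{sec:heur}, to be used according to the room available around the rod.

\begin{lem}[Correctors]\label{lem:cor}
For all $z\in Z$, there are fields $w_z^R,w_z^{r_0},w_z^a\in\Vc$ that coincide with $b_z$ in $I(z)$, that vanish outside $I^R(z)$, $I^{r_0}(z)$, $I^{(1+\vartheta/2)a}(z)$, respectively, and that satisfy
\begin{equation}\label{eq:cor-en}
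\|\nabla w_z^R\|^2+\|\nabla w_z^{r_0}\|^2\lesssim\tfrac1N,\qquad\|\nabla w_z^a\|^2\lesssim\tfrac LN.
\end{equation}
In addition, the following reciprocity formula holds for all $v\in\Vc$:
\begin{equation}\label{eq:recip}
\Big|\langle w_z^R,v\rangle+\tfrac1Nm(z)\cdot\As_1(v_a-v_R)(z)\Big|\lesssim\delta N^{-\frac12}\|\nabla v\|_{\Ld^2(I^R(z))}.
\end{equation}
\end{lem}

\begin{proof}
In $I^{2a}(z)$, the field $b_z$ is divergence-free with $|b_z|\lesssim\ell$ and $|\nabla b_z|\lesssim1$. Thus $w_z^a:=\Tc b_z$ satisfies $\|\nabla w_z^a\|^2\lesssim\ell^3\simeq L/N$. Divergence-free fields supported in a small ball have zero mean, so all the fields constructed here belong to $\Vc$. We split the rest of the proof into two steps.

\step{1} Construction of $w_z^r$ for $r\in\{r_0,R\}$.\\
For both values we have $\log(r/a)\simeq L$ and $r\le\ell L^{-2}$. Set
\[F(s):=\frac{4\pi}{\log(r/a)}\big(\Id-\tfrac12\xi\otimes\xi\big)b_z(x+s\xi),\qquad e:=b_z-w_F^{a,r},\qquad w_z^r:=w_F^{a,r}+\Tc e.\]
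Then $w_z^r=b_z$ in $I(z)$. Since $|F|\lesssim\ell/L$, the bounds~\eqref{eq:line} and~\eqref{eq:k1} give $\|\nabla w_F^{a,r}\|^2\lesssim\ell^3/L$, as well as $|\nabla e|\lesssim\frac\ell{La}$ in $I^{2a}(z)$. The bound on $W_{a,r}$ gives $|e|\lesssim\ell$ there.

The last bound improves away from the ends. For $|y^\perp|\le2a$ and $4a\le|t|\le r$, we have $W_{a,r}(y^\perp+t\xi)=\G(t\xi)+O(at^{-2}+r^{-1})$. Hence
\[\int_\R W_{a,r}(y^\perp+t\xi)\,dt=\frac{\log(r/a)}{4\pi}(\Id+\xi\otimes\xi)+O(1).\]
The inverse of $\Id+\xi\otimes\xi$ is $\Id-\frac12\xi\otimes\xi$. For $y=x+s\xi+y^\perp\in I^{2a}(z)$ with $|s|\le\ell-r$, we deduce
\[w_F^{a,r}(y)=b_z(x+s\xi)+O\big(\|F\|_\infty+r\|F'\|_\infty\big)=b_z(y)+O(\ell/L).\]
As $H_t$ preserves the coordinate $s$, Lemma~\ref{lem:trunc} yields
\begin{equation}\label{eq:Te}
\|\nabla\Tc e\|^2\lesssim\ell a^2\big(\tfrac\ell{La}\big)^2+ra^2\big(\tfrac\ell a\big)^2\lesssim\tfrac{\ell^3}{L^2}\simeq\tfrac1{NL},
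\end{equation}
and~\eqref{eq:cor-en} follows.

\step{2} Proof of~\eqref{eq:recip}.\\
Take $r=R$, so that $\log(R/a)=L-2\log L$. By~\eqref{eq:b-axis} and Hypothesis~\ref{hyp:scal},
\[F(s)=-\frac{3s}{2N\ell^3}\,m(z)+O\big(\delta\tfrac\ell L\big).\]
Insert this into~\eqref{eq:line}. The main term gives $-\frac1Nm(z)\cdot\As_1(v_a-v_R)(z)$. By~\eqref{eq:k1}, the remainder generates a field that vanishes outside $I^R(z)$ and has energy $\lesssim\delta^2\ell^3/L\simeq\delta^2/N$. The contribution of $\Tc e$ is bounded by~\eqref{eq:Te}.
\end{proof}

\section{Statistical estimates}\label{sec:stat}

In this section, time is fixed and $P$ is any probability density on $Z^N$. We introduce the empirical measure and the mollified density,
\[\mu:=\frac1N\sum_i\delta_{z_i},\qquad\rho(y):=\frac1N\sum_i\zeta(y-x_i),\qquad\zeta(y):=\ell^{-3}e^{-|y|/\ell},\qquad\rho_i:=\rho(x_i).\]
The exponential profile ensures that
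\begin{equation}\label{eq:Harnack}
|\nabla\zeta|\le\tfrac1\ell\zeta,\qquad\rho(y)\le e^{|y-y'|/\ell}\rho(y').
\end{equation}
Let $S_r$ be the set of indices $i$ such that $\dist(\Sigma_i,\Sigma_n)>2r$ for all $n\ne i$. Thus $S_R\subset S_{r_0}\subset J_0$. Given a threshold $K$, the unfavorable parts of a configuration are measured by
\begin{gather*}
\bfr:=\tfrac1N\sharp\{i:\rho_i\ge K\},\qquad O_K:=\{y:\rho(y)\ge e^{-2}K\},\qquad\nfr_r:=\tfrac1N\sharp\{i\notin S_r\},\\
\cfr:=\frac1{N^2\ell^3}\sum_{n<i}\frac{\one_{\dist(\Sigma_i,\Sigma_n)\le2R}}{1+\rho_i}\log\frac2{|\xi_i\times\xi_n|}.
\end{gather*}

\begin{prop}\label{prop:stat}$ $
\begin{enumerate}[(i)]
\item \emph{Dense regions:} for all large enough $K$, with a constant independent of $K$,
\[\E\big[\bfr+|O_K|\big]\lesssim\tfrac1{\log K}\Hc+\tfrac1L.\]
\item \emph{Close encounters:}
$\E\big[\nfr_R+L\nfr_{r_0}+\cfr\big]\lesssim\Hc+\frac1L$.
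\item \emph{Fluctuations:} for any deterministic kernel $\kappa$ with $|\kappa|\lesssim k_R$,
\[\E\bigg[\int_\T\frac1{1+\rho(y)}\Big|\int_Z\kappa(y,\cdot)\,(d\mu-f\,dz)\Big|^2dy\bigg]\lesssim\Hc+\tfrac{\log L}L.\]
\end{enumerate}
\end{prop}

\begin{proof}
We reveal the rods one at a time. This use of conditional laws is classical in entropy inequalities~\cite{Marton}; martingale arguments for propagation of chaos appear in~\cite{LLN}. We split the proof into five steps.

\step{1} Conditional densities.\\
Let $p_i$ be the conditional density of $z_i$ given $z_1,\dots,z_{i-1}$. Set
\[H_i:=\int_Zp_i\log\tfrac{p_i}f,\qquad p:=\frac1N\sum_ip_i,\qquad\hfr:=p\log\tfrac pf-p+f\ge0,\]
and $\rho^p(y):=\int_Z\zeta(y-x)p(z)\,dz$. The function $\rho^p$ also satisfies~\eqref{eq:Harnack}. The chain rule and convexity give
\begin{equation}\label{eq:chain}
\E\Big[\int_Z\hfr\Big]\le\frac1N\sum_i\E[H_i]=\Hc.
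\end{equation}
For a bounded deterministic kernel $\kappa$, the terms $\kappa(\cdot,z_i)-\int\kappa(\cdot,z)p_i(z)dz$ are martingale increments in $\Ld^2(\T)$. Therefore
\begin{equation}\label{eq:mart}
\E\bigg[\Big\|\int_Z\kappa(\cdot,z)\,(d\mu-p\,dz)\Big\|^2\bigg]\le\frac1N\sup_z\|\kappa(\cdot,z)\|^2.
\end{equation}
In particular, $\E[\|\rho-\rho^p\|^2]\lesssim(N\ell^3)^{-1}\lesssim\frac1L$. We shall also use the entropy inequality
\begin{equation}\label{eq:DV}
\int_ZYp_i\le H_i+\log\int_Ze^Yf.
\end{equation}

\step{2} Proof of (i).\\
Set $A:=e^{-2}K$. If $\rho_i\ge K$, then $B_\ell(x_i)\subset O_K$ by~\eqref{eq:Harnack}. Hence $\bfr+|O_K|\lesssim\int_{O_K}\rho$. Distinguishing the cases $\rho^p\ge\frac12\rho$ and $\rho^p<\frac12\rho$, we find
\[\rho\,\one_{\rho\ge A}\le4\big(\rho^p-\tfrac A4\big)_++\tfrac4A|\rho-\rho^p|^2.\]
The last term has expected integral $\lesssim\frac1L$. As $f$ and $\int\zeta$ are bounded, there is $A'\simeq A$ such that
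\[\int_\T\big(\rho^p-\tfrac A4\big)_+\lesssim\int_Z(p-A'f)_+\le\frac1{\log A'-1}\int_Z\hfr.\]
We conclude by~\eqref{eq:chain}.

\step{3} Proof of (ii).\\
For fixed $\xi$ and $z_n$, the set of centers $x$ with $\dist(\Sigma(z),\Sigma_n)\le2r$ is the $2r$-neighborhood of a parallelogram with sides $2\ell$. Its volume is $\lesssim\ell^2r$. Let $E_i$ be the set of $z$ for which this inequality holds for some $n<i$. Then~\eqref{eq:DV} with $Y=t\one_{E_i}$ gives
\[t\int_{E_i}p_i\le H_i+Ce^tN\ell^2r.\]
Choose $(r,t)=(R,1)$ or $(r,t)=(r_0,\frac L4)$. In both cases the last term is $\lesssim\frac1L$. Averaging over $i$, and repeating the argument with the order of the rods reversed, we obtain the bounds on $\nfr_R$ and $L\nfr_{r_0}$.

For $\cfr$, fix $z_1,\ldots,z_{i-1}$ and set $\rho^{<i}:=\frac1N\sum_{n<i}\zeta(\cdot-x_n)\le\rho$. Define
\[\lambda_n(z):=\frac{\one_{\dist(\Sigma(z),\Sigma_n)\le2R}}{e^3N\ell^3(1+\rho^{<i}(x))},\qquad Y_i(z):=\sum_{n<i}\lambda_n(z)\log\frac2{|\xi\times\xi_n|}.\]
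Since $\lambda_n(z)\ne0$ implies $|x-x_n|\le3\ell$, we have $\sum_{n<i}\lambda_n\le1$. Convexity of the exponential and integrability of $|\xi\times\xi_n|^{-1}$ on $\Sp^2$ yield
\[\int_Ze^{Y_i}f\le1+\sum_{n<i}\int_Z\frac{2\lambda_n f}{|\xi\times\xi_n|}\le1+C\frac R\ell.\]
As $\cfr\le\frac{e^3}N\sum_iY_i(z_i)$, the claim follows from~\eqref{eq:DV} and~\eqref{eq:chain}.

\step{4} Proof that
\begin{equation}\label{eq:det}
\int_\T\frac1{1+\rho^p(y)}\Big(\int_Zk_R(y,\cdot)\,|p-f|\Big)^2dy\lesssim\int_Z\hfr.
\end{equation}
Split $|p-f|=q_1+q_2$, with $q_1$ carried by $\{p\le4f\}$ and $q_2$ by its complement. Then $q_1^2\lesssim\hfr$, $q_2\lesssim\hfr$, and $q_2\le p$. By~\eqref{eq:k1} and Schur's test, the contribution of $q_1$ is $\lesssim\int q_1^2\lesssim\int\hfr$.

For $q_2$, we expand the square and use~\eqref{eq:k2} and~\eqref{eq:Harnack}. This bounds its contribution by a constant times
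\[\int_Z\frac{q_2(z)}{1+\rho^p(x)}\bigg(\ell^{-3}\int_{|x'-x|\le4\ell}p(z')\log\frac2{|\xi\times\xi'|}\,dz'\bigg)dz.\]
By Young's inequality in the form $pt\le\hfr+fe^t$, the bracket is $\lesssim1+\ell^{-3}\int_{|x'-x|\le4\ell}\hfr(z')\,dz'$. The first term contributes at most $\int q_2\lesssim\int\hfr$. For the second one, we exchange the integrals and use
\[\ell^{-3}\int_{|x-x'|\le4\ell}\frac{p(z)}{1+\rho^p(x)}\,dz\lesssim\frac{\rho^p(x')}{1+\rho^p(x')}\le1.\]
This proves~\eqref{eq:det}.

\step{5} Proof of (iii).\\
Consider the event $\mathcal A_y:=\{\rho^p(y)>4(1+\rho(y))\}$. Outside $\mathcal A_y$, the integrand in~(iii) is bounded by a constant times
\[\Big|\int_Z\kappa(y,\cdot)(d\mu-p\,dz)\Big|^2+\frac1{1+\rho^p(y)}\Big(\int_Zk_R(y,\cdot)|p-f|\Big)^2.\]
By~\eqref{eq:mart} and~\eqref{eq:k1}, the first term contributes $\lesssim(N\ell^3)^{-1}\log(2\ell/R)\lesssim\frac{\log L}L$. By~\eqref{eq:det} and~\eqref{eq:chain}, the second one contributes $\lesssim\Hc$.

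On $\mathcal A_y$, we use the crude bound $k_R(y,z)\lesssim L^2\zeta(y-x)$, which shows that the integrand is $\lesssim L^4(1+\rho(y))$. The variables $\ell^3\zeta(y-x_i)$ take values in $[0,1]$, where $e^{-t}\le1-\frac t2$. Successive conditioning thus gives
\[\E\Big[\exp\Big(N\ell^3\big(\tfrac12\rho^p(y)-\rho(y)\big)\Big)\Big]\le1.\]
On $\mathcal A_y$ we have $\frac12\rho^p-\rho\ge2+\rho$, so that $\E[(1+\rho(y))\one_{\mathcal A_y}]\le e^{-N\ell^3}$. Since $L^4e^{-N\ell^3}\lesssim\frac1L$, the proof is complete.
\end{proof}

\section{Proof of the mean-field result}\label{sec:proof}

This section is devoted to the proof of Theorem~\ref{th:main}. By Proposition~\ref{prop:stat}(i), we can fix $K\simeq1$ such that, at all times in $[0,T]$,
\begin{equation}\label{eq:choiceK}
\|\phi\|_{\Ld^\infty}\,\E[\bfr]\le\tfrac12\Hc+\tfrac CL.
\end{equation}
Let $\chi:\R^+\to[0,1]$ be smooth, with $\chi=1$ on $[0,K]$ and $\chi=0$ on $[2K,\infty)$. Set
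\[\chi_i:=\chi(\rho_i),\qquad\Phi:=\sum_i\phi(z_i),\qquad\Psi:=\sum_i\chi_i\phi(z_i),\qquad\Ec:=\tfrac1N\E[\log P-\Psi].\]
The reference potential $\Psi$ is the one of the limit, $\Phi$, modulated by the mollified microscopic density. Since $\Hc=\frac1N\E[\log P-\Phi]$, the choice~\eqref{eq:choiceK} ensures that
\begin{equation}\label{eq:equiv}
|\Ec-\Hc|\le\tfrac12\Hc+\tfrac CL.
\end{equation}
We split the proof into four steps.

\step{1} Forces generated by the modulation.\\
The function $\Psi$ is Lipschitz, and almost everywhere
\[\nabla_{z_i}\Psi=\chi_i\nabla\phi(z_i)+(\Gamma_i,0),\qquad\Gamma_i:=\sum_n\phi(z_n)\nabla_{x_i}\chi_n.\]
Only indices in $\Bc:=\{n:K\le\rho_n\le2K\}$ contribute to the last sum. As $\chi_n$ depends only on differences of centers, \eqref{eq:Harnack} gives for all vectors $U_1,\dots,U_N$,
\begin{equation}\label{eq:Gamma}
\Big|\frac1N\sum_i\Gamma_i\cdot U_i\Big|\lesssim\frac1{N^2\ell}\sum_{n\in\Bc}\sum_i\zeta(x_n-x_i)\,|U_n-U_i|.
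\end{equation}
Define $\omega(y):=\frac1N\sum_{n\in\Bc}\ell^{-3}e^{-|y-x_n|/(2\ell)}$, which satisfies $\omega(y)\le e^{|y-y'|/(2\ell)}\omega(y')$. We claim that
\begin{gather}
\omega\lesssim1,\qquad\int_\T\omega+\frac1N\sum_i\omega(x_i)+\int_\T\rho\,\omega\lesssim\bfr,\label{eq:om1}\\
\frac1N\sum_{n\in\Bc}\zeta(y-x_n)\lesssim(1+\rho(y))^{-\frac12}\,\omega(y).\label{eq:om2}
\end{gather}
Indeed, a ball of radius $\ell$ contains at most $2e^2KN\ell^3$ centers $x_i$ with $\rho_i\le2K$. Therefore
\begin{equation}\label{eq:good}
\sup_y\ \frac1N\sum_{i:\rho_i\le2K}\ell^{-3}e^{-|y-x_i|/(2\ell)}\lesssim1,
\end{equation}
and in particular $\omega\lesssim1$. Clearly $\int\omega\lesssim\frac1N\sharp\Bc\le\bfr$. In $\frac1N\sum_i\omega(x_i)$, the indices with $\rho_i\ge K$ contribute $\lesssim\bfr$ because $\omega\lesssim1$. The others contribute $\lesssim\frac1N\sharp\Bc$ by exchanging the sums and using~\eqref{eq:good}. Since $\zeta\ast\omega\lesssim\omega$, the bound on $\int\rho\,\omega$ follows, and~\eqref{eq:om1} is proved. For $n\in\Bc$, \eqref{eq:Harnack} gives $e^{-|y-x_n|/\ell}\le1\wedge\frac{2K}{\rho(y)}$, which implies~\eqref{eq:om2}.

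From~\eqref{eq:Gamma} and~\eqref{eq:om2} we deduce $\ell|\Gamma_i|\lesssim\one_{i\in\Bc}+(1+\rho_i)^{-1/2}\omega(x_i)$. Now set
\[G_i:=\chi_i\big(\nabla_x\phi(z_i),m(z_i)\big)+(\Gamma_i,0).\]
By the above and~\eqref{eq:om1},
\begin{equation}\label{eq:G}
|G_i|_\ell\lesssim(1+\rho_i)^{-\frac12},\qquad\frac1N\sum_i\big|G_i-(0,m(z_i))\big|_\ell^2\lesssim\ell^2+\bfr.
\end{equation}
The vector $G_i$ differs from $\nabla_{z_i}\Psi$ only by the tension, whose direction $\xi_i$ is orthogonal to $\As_1V_i(z_i)$ for any rigid motion $V_i$. Hence, for all admissible $\vb$,
\begin{equation}\label{eq:work}
\nabla\Psi\cdot\dot X[\vb]=\sum_iG_i\cdot\As V_i(z_i).
\end{equation}

\step{2} Two-scale ansatz and evolution of $\Ec$.\\
With the correctors of Lemma~\ref{lem:cor}, set
\[w_i:=\left\{\begin{array}{ll}w_{z_i}^R&\text{if }i\in S_R,\\w_{z_i}^{r_0}&\text{if }i\in S_{r_0}\setminus S_R,\\w_{z_i}^a&\text{if }i\in J_0\setminus S_{r_0},\end{array}\right.\qquad\wb:=\Big(\bar u+\sum_{i\in J_0}w_i,\ \bar V_{z_1},\dots,\bar V_{z_N}\Big).\]
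The neighborhoods carrying the $w_i$'s are pairwise disjoint, and each of them meets no other rod. Thus $\wb$ is admissible, and $\dot X[\wb]=(\bar c(z_i))_i$. The ansatz will never be differentiated with respect to $X$. For admissible $\vb$, define the remainder
\[\Rc(\vb):=\int_\T h\cdot v-\Qc(\wb,\vb)-\tfrac1N\nabla\Psi\cdot\dot X[\vb],\]
and let $\|\Rc\|_*$ be its norm as a linear form for the scalar product $\Qc$. We claim that
\begin{equation}\label{eq:dE}
\frac d{dt}\Ec+\tfrac12\E\big[\Qc(\ub-\wb)\big]\le\tfrac12\E\big[\|\Rc\|_*^2\big]+C\,\E[\bfr].
\end{equation}

Test~\eqref{eq:Smol} with $\log(P+\epsilon)$ and let $\epsilon\downarrow0$. This shows that $\E[|\nabla\log P|^2]$ is integrable in time and that $\frac d{dt}\E[\log P]=\E[\nabla\log P\cdot\dot X[\ub]]$. Testing with $\Psi$ gives $\frac d{dt}\E[\Psi]=\E[\partial_t\Psi+\nabla\Psi\cdot\dot X[\ub]]$. Moreover, since $\partial_t\phi+\bar c\cdot\nabla\phi=-\Div(\bar c)$, an integration by parts yields
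\[\E\big[\nabla\log P\cdot\dot X[\wb]\big]=\E\big[(\partial_t+\dot X[\wb]\cdot\nabla)\Phi\big].\]
Combining these three identities, we obtain
\begin{equation}\label{eq:dE0}
\frac d{dt}\Ec=\tfrac1N\E\big[\nabla(\log P-\Psi)\cdot\dot X[\ub-\wb]\big]+\tfrac1N\E\big[(\partial_t+\dot X[\wb]\cdot\nabla)(\Phi-\Psi)\big].
\end{equation}
By~\eqref{eq:Stokes} and~\eqref{eq:force}, tested with $\vb=\ub-\wb$,
\[\tfrac1N\nabla(\log P-\Psi)\cdot\dot X[\vb]=-\Qc(\vb)+\Rc(\vb)\le-\tfrac12\Qc(\vb)+\tfrac12\|\Rc\|_*^2.\]
The last term in~\eqref{eq:dE0} is the expectation of
\[\frac1N\sum_i(1-\chi_i)(\partial_t\phi+\bar c\cdot\nabla\phi)(z_i)-\frac1N\sum_i\Gamma_i\cdot\bar u(x_i).\]
The first sum is $\lesssim\bfr$. By~\eqref{eq:Gamma}, as $\bar u$ is Lipschitz and $\frac{|y|}\ell\zeta(y)\lesssim\ell^{-3}e^{-|y|/(2\ell)}$, the second one is $\lesssim\frac1N\sum_i\omega(x_i)\lesssim\bfr$. This proves~\eqref{eq:dE}.

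\step{3} Proof that
\begin{equation}\label{eq:R}
\E\big[\|\Rc\|_*^2\big]\lesssim\Hc+\delta^2.
\end{equation}
Fix a configuration and an admissible motion $\vb$. By~\eqref{eq:Doi}, we have $\int h\cdot v-\langle\bar u,v\rangle=\int\tau:\nabla v$. In~\eqref{eq:work}, we write $V_i=(V_i-v_a)+(v_a-v_R)+v_R$. Setting $\Theta_v(z):=(\nabla_x\phi(z),m(z))\cdot\As v_R(z)$, we obtain $\Rc(\vb)=\Rc_1+\dots+\Rc_5$, where
\begin{align*}
\Rc_1&:=-\sum_{i\in S_R}\Big(\langle w_i,v\rangle+\tfrac1NG_i\cdot\As(v_a-v_R)(z_i)\Big),\\
\Rc_2&:=-\sum_{i\in J_0\setminus S_R}\langle w_i,v\rangle+a^{-2}\sum_{i\notin J_0}\int_{I_i}b_{z_i}\cdot(v-V_i)-\frac1N\sum_iG_i\cdot\As(V_i-v_a)(z_i),\\
\Rc_3&:=-\frac1N\sum_{i\notin S_R}G_i\cdot\As(v_a-v_R)(z_i),\\
\Rc_4&:=\int_\T\tau:\nabla v-\frac1N\sum_i\chi_i\Theta_v(z_i),\qquad\qquad
\Rc_5:=-\frac1N\sum_i\Gamma_i\cdot\As_0v_R(z_i).
\end{align*}
We estimate these terms in five substeps.

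\substep{3.1} Proof that $|\Rc_1|^2\lesssim(\delta^2+\bfr)\|\nabla v\|^2$.\\
By~\eqref{eq:k1}, we have $\|k_a(\cdot,z)\|^2\lesssim L\ell^{-3}\simeq N$. In view of~\eqref{eq:recip} and~\eqref{eq:near}, the $i$-th summand is thus
\[\lesssim N^{-\frac12}\big(\delta+|G_i-(0,m(z_i))|_\ell\big)\|\nabla v\|_{\Ld^2(I_i^R)}.\]
The sets $I_i^R$ with $i\in S_R$ are disjoint, and we conclude by the Cauchy--Schwarz inequality and~\eqref{eq:G}.

\substep{3.2} Proof that $|\Rc_2|^2\lesssim(\nfr_R+L\nfr_{r_0}+\frac1L)\Qc(\vb)$.\\
For the first sum, we use~\eqref{eq:cor-en} and the disjointness of the supports. For the second one, we use $a^{-2}\int_{I_i}|b_{z_i}|^2\lesssim\ell^3\simeq L/N$ and $S_{r_0}\subset J_0$. In the third one, as $\sigma$ is radial, we have $V_i-v_a=\sigma_a\ast(V_i-v)$ on $\Sigma_i$. This vanishes if $i\in J$, and otherwise
\[|G_i\cdot\As(V_i-v_a)(z_i)|\lesssim\ell^{-2}a^{-2}\int_{I_i}|v-V_i|\lesssim\ell^{-\frac32}a^{-1}\|v-V_i\|_{\Ld^2(I_i)}.\]
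The third sum is therefore $\lesssim(N\ell^3)^{-1/2}\Qc(\vb)^{1/2}$.

\substep{3.3} Proof that $|\Rc_3|^2\lesssim(\nfr_R+\cfr)\|\nabla v\|^2$.\\
By~\eqref{eq:near} and~\eqref{eq:G},
\[|\Rc_3|^2\lesssim\Big\|\frac1N\sum_{i\notin S_R}(1+\rho_i)^{-\frac12}\,\one_{I_i^R}\,k_a(\cdot,z_i)\Big\|^2\|\nabla v\|^2.\]
Expand the square. The diagonal terms sum to $\lesssim\nfr_R$. An off-diagonal term vanishes unless $\dist(\Sigma_i,\Sigma_n)\le2R$, in which case $\rho_i\simeq\rho_n$. By~\eqref{eq:k2}, these terms sum to $\lesssim\cfr$.

\substep{3.4} Estimate of $\Rc_4$.\\
We first show that
\begin{equation}\label{eq:mean}
\int_Z\Theta_vf=\int_\T\tau:\nabla v+O(\ell\|\nabla v\|).
\end{equation}
The field $x\mapsto\As_0v_R(x,\xi)$ is divergence-free, so $\int_Z\nabla_xf\cdot\As_0v_R=0$. Next,
\[\As_1v_R(z)=\frac3{2\ell^3}\int_{-\ell}^\ell s^2\int_0^1(\sigma_R\ast\nabla v)(x+ts\xi)\,\xi\,dt\,ds.\]
For fixed $\xi$, this is the convolution of $(\nabla v)\xi$ with a measure of integral one and bounded variation supported in $\overline{B_{2\ell}}$. Moving the convolution onto the Lipschitz function $fm$ and using~\eqref{eq:tau}, we get~\eqref{eq:mean}.

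By~\eqref{eq:far}, there is a deterministic kernel $\kappa$ with $|\kappa|\lesssim k_R$ and $\Theta_v(z)=\int_\T\kappa(y,z)\cdot(v,\nabla v)(y)\,dy$. Hence
\[\Rc_4=\int_\T(v,\nabla v)(y)\cdot\Big(\int_Z\kappa(y,z)\big(f\,dz-\chi(\rho(x))\,d\mu(z)\big)\Big)dy+O(\ell\|\nabla v\|).\]
Define $\Lambda(y):=\int_Zk_R(y,\cdot)\,d\mu$ and
\[\Xi(y):=(1+\rho(y))^{-\frac12}\Big(\Big|\int_Z\kappa(y,\cdot)(d\mu-f\,dz)\Big|+\Big|\int_Zk_R(y,\cdot)(d\mu-f\,dz)\Big|\Big).\]
By~\eqref{eq:k1}, we have
\begin{equation}\label{eq:Lambda}
(1+\rho)^{-\frac12}\Lambda\lesssim\Xi+1.
\end{equation}
If $y\notin O_K$, then $\chi(\rho(x))=1$ whenever $|x-y|\le2\ell$, and $\rho(y)\lesssim1$. The bracket in the above formula for $\Rc_4$ is then $\lesssim\Xi(y)$. If $y\in O_K$, we use $\chi(\rho(x))\lesssim(1+\rho(y))^{-1/2}$ for $|x-y|\le2\ell$, and~\eqref{eq:Lambda} shows that the bracket is $\lesssim\Xi(y)+1$. By Poincar\'e's inequality, we conclude that
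\[|\Rc_4|^2\lesssim\big(\ell^2+\|\Xi\|^2+|O_K|\big)\|\nabla v\|^2.\]

\substep{3.5} Estimate of $\Rc_5$.\\
We apply~\eqref{eq:Gamma} with $U_i=\As_0v_R(z_i)$. By~\eqref{eq:far},
\[|U_n-U_i|\lesssim\ell\int_\T\big(k_R(\cdot,z_n)+k_R(\cdot,z_i)\big)|\nabla v|+|v_\ell(x_n)-v_\ell(x_i)|.\]
Let $\gamma$ be a minimizing geodesic from $x_n$ to $x_i$. The last term is $\lesssim\ell^{-2}\int_{\dist(y,\gamma)\le\ell}|\nabla v|(y)\,dy$, and on this set we have $\zeta(x_n-x_i)\le e^2\ell^3\zeta(y-x_n)\zeta(y-x_i)$. We thus obtain $|\Rc_5|\lesssim\int_\T(g_1+g_2+g_3)|\nabla v|$, where
\begin{gather*}
g_1(y):=\frac1N\sum_{n\in\Bc}\rho_nk_R(y,z_n),\qquad g_2(y):=\frac1{N^2}\sum_ik_R(y,z_i)\sum_{n\in\Bc}\zeta(x_n-x_i),\\
g_3(y):=\rho(y)\,\frac1N\sum_{n\in\Bc}\zeta(y-x_n).
\end{gather*}
The function $g_1$ vanishes unless $e^{-2}K\le\rho\le2e^2K$, so $g_1\lesssim\Xi+\one_{O_K}$ by~\eqref{eq:Lambda}. By~\eqref{eq:om2}, \eqref{eq:Harnack}, and~\eqref{eq:Lambda}, we also have
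\[g_2\lesssim(1+\rho)^{-\frac12}\Lambda\,\omega\lesssim\Xi+\omega,\qquad g_3\lesssim\rho^\frac12\omega.\]
In view of~\eqref{eq:om1}, this gives
\[|\Rc_5|^2\lesssim\big(\|\Xi\|^2+|O_K|+\bfr\big)\|\nabla v\|^2.\]

\medskip
Collecting the five substeps, we have shown for almost every configuration that
\[\|\Rc\|_*^2\lesssim\delta^2+\bfr+|O_K|+\nfr_R+L\nfr_{r_0}+\cfr+\|\Xi\|^2.\]
The claim~\eqref{eq:R} now follows from Proposition~\ref{prop:stat}.

\step{4} Conclusion.\\
Inserting~\eqref{eq:R} and~\eqref{eq:choiceK} into~\eqref{eq:dE}, we find
\[\frac d{dt}\Ec+\tfrac12\E\big[\Qc(\ub-\wb)\big]\le C(\Hc+\delta^2).\]
Integrate in time, use~\eqref{eq:equiv} to pass from $\Ec$ to $\Hc$, and apply Gronwall's lemma. This yields
\begin{equation}\label{eq:final}
\sup_{0\le t\le T}\Hc(t)+\int_0^T\E\bigg[\Big\|\nabla\Big(u-\bar u-\sum_{i\in J_0}w_i\Big)\Big\|^2\bigg]dt\lesssim\Hc(0)+\delta^2.
\end{equation}
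Finally, the $w_i$'s have disjoint supports contained in tubes of radius $R$. Poincar\'e's inequality in these tubes and~\eqref{eq:cor-en} give $\|\sum_iw_i\|^2\lesssim R^2L\le\ell^2$. Together with~\eqref{eq:final} and Poincar\'e's inequality on $\T$, this proves~\eqref{eq:main}.\qed

\begin{thebibliography}{99}

\bibitem{All} G.~Allaire. Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes.~I. {\em Arch. Rational Mech. Anal.}, 113:209--259, 1990.

\bibitem{B70} G.~K. Batchelor. Slender-body theory for particles of arbitrary cross-section in Stokes flow. {\em J. Fluid Mech.}, 44:419--440, 1970.

\bibitem{B71} G.~K. Batchelor. The stress generated in a non-dilute suspension of elongated particles by pure straining motion. {\em J. Fluid Mech.}, 46:813--829, 1971.

\bibitem{B77} G.~K. Batchelor. The effect of Brownian motion on the bulk stress in a suspension of spherical particles. {\em J. Fluid Mech.}, 83:97--117, 1977.

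\bibitem{BDG} A.~Bernou, M.~Duerinckx, and A.~Gloria. Homogenization of active suspensions and reduction of effective viscosity. Preprint, arXiv, January 2023.

\bibitem{BJW} D.~Bresch, P.-E. Jabin, and Z.~Wang. Mean field limit and quantitative estimates with singular attractive kernels. {\em Duke Math. J.}, 172, 2023.

\bibitem{CM} D.~Cioranescu and F.~Murat. Un terme \'etrange venu d'ailleurs. In {\em Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar, Vol.~II}. Pitman, 1982.

\bibitem{DE} M.~Doi and S.~F. Edwards. {\em The theory of polymer dynamics}. Oxford University Press, 1986.

\bibitem{D23} M.~Duerinckx. Semi-dilute rheology of particle suspensions: derivation of Doi-type models. arXiv:2302.01466.

\bibitem{DG} M.~Duerinckx and A.~Gloria. Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions. {\em Arch. Ration. Mech. Anal.}, 239:1025--1060, 2021.

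\bibitem{HW} M.~Hillairet and D.~Wu. Effective viscosity of a polydispersed suspension. {\em J. Math. Pures Appl.}, 138:413--447, 2020.

\bibitem{HL} E.~J. Hinch and L.~G. Leal. The effect of Brownian motion on the rheological properties of a suspension of non-spherical particles. {\em J. Fluid Mech.}, 52:683--712, 1972.

\bibitem{HLM} R.~M. H\"ofer, M.~Leocata, and A.~Mecherbet. Derivation of the viscoelastic stress in Stokes flows induced by non-spherical Brownian rigid particles through homogenization. arXiv:2202.09317.

\bibitem{HMS} R.~M. H\"ofer, A.~Mecherbet, and R.~Schubert. Non-existence of mean-field models for particle orientations in suspensions. arXiv:2210.15382.

\bibitem{HPS} R.~M. H\"ofer, C.~Prange, and F.~Sueur. Motion of several slender rigid filaments in a Stokes flow. {\em J. \'Ec. polytech. Math.}, 9, 2022.

\bibitem{HS} R.~M. H\"ofer and R.~Schubert. The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 38:1897--1927, 2021.

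\bibitem{JW} P.-E. Jabin and Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. {\em Invent. Math.}, 214:523--591, 2018.

\bibitem{KA} J.~G. Kirkwood and P.~L. Auer. The visco-elastic properties of solutions of rod-like macromolecules. {\em J. Chem. Phys.}, 19:281--283, 1951.

\bibitem{La} J.~La. Global well-posedness of strong solutions of Doi model with large viscous stress. {\em J. Nonlinear Sci.}, 29, 2019.

\bibitem{LLN} T.~S. Lim, Y.~Lu, and J.~Nolen. Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model. {\em SIAM J. Math. Anal.}, 52, 2020.

\bibitem{LM} P.-L. Lions and N.~Masmoudi. Global existence of weak solutions to some micro-macro models. {\em C. R. Math. Acad. Sci. Paris}, 345:15--20, 2007.

\bibitem{Marton} K.~Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. {\em Ann. Probab.}, 24:857--866, 1996.

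\bibitem{MOS} Y.~Mori, L.~Ohm, and D.~Spirn. Theoretical justification and error analysis for slender body theory. {\em Comm. Pure Appl. Math.}, 73, 2020.

\bibitem{OT} F.~Otto and A.~E. Tzavaras. Continuity of velocity gradients in suspensions of rod-like molecules. {\em Comm. Math. Phys.}, 277:729--758, 2008.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. {\em Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}

\end{document}
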